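\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Definition}{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\G{\mathcal G}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cE{\mathcal E}
\def\cB{\mathcal B}
\def\cP{\mathcal P}
\def\Pr{\operatorname{\mathbb P}}
\def\E{\operatorname{\mathbb E}}
\def\Bin{\operatorname{Bin}}
\def\dvec{\boldsymbol d}
\def\xvec{\boldsymbol x}
\def\zvec{\boldsymbol z}
\def\one{\boldsymbol 1}
\def\low{G^L}
\def\up{G^U}
\def\eps{\varepsilon}

\title{Sandwiching random regular graphs beyond the limits of coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

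\begin{document}
\maketitle

\begin{abstract}
The sandwich conjecture of Kim and Vu, now a theorem of Behague, Il'kovi\v c and Montgomery, places the random $d$-regular graph $\G(n,d)$ between binomial random graphs of average degrees $d\pm w$, where $w=o(d)$. For $\log n\ll d\le n/2$, any such coupling needs $w=\Omega(\sqrt{d\log n})$. In this paper, we show that the conclusions of a sandwich hold in a much narrower window. For every property certified by a subgraph of maximum degree $\varDelta$, spanning or not, one can take $w=O(\varDelta\log n)$. This bound does not grow with $d$, and its order is optimal. The theorem extends to non-monotone properties, to circuits of bounded depth, and to near-regular degree sequences. The proofs rest on an estimate for the probability of an edge, conditioned on that edge being pivotal.

As an application, for every $d\le n/2$ the chromatic numbers of $\G(n,d)$ and $\G(n,d/n)$ can be coupled to differ by $O(\log^3n)$. The non-concentration theorem of Heckel and Riordan therefore holds for dense random regular graphs. We also translate certifiable graph parameters and percolation thresholds.
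\end{abstract}

\section{Introduction}

Much of what is known about random graphs was first proved for the binomial model $\G(n,p)$, whose edges are independent. The uniform random graph $\G(n,\dvec)$ with degree sequence $\dvec=(d_1,\ldots,d_n)$ has no such independence, and neither has its special case, the random $d$-regular graph $\G(n,d)$. Direct arguments for these models tend to be long and to depend on the range of the degrees. Yet the answers are often the same as for $\G(n,p)$. One would like a general theorem which explains this and carries results from one model to the other. The following statement was conjectured by Kim and Vu~\cite{KV} in 2004 for that purpose.

\begin{theorem}[Behague, Il'kovi\v c and Montgomery~\cite{BIM}]\label{t:KV}
If $d\gg\log n$, then for some $p_1,p_2=(1+o(1))d/n$ the graphs $\low\sim\G(n,p_1)$, $G\sim\G(n,d)$ and $\up\sim\G(n,p_2)$ can be coupled so that $\low\subseteq G\subseteq\up$ asymptotically almost surely (a.a.s.).
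\end{theorem}

Throughout the paper we write
\begin{equation}\label{e:p12}
p_1=\frac{d-w}{n-1},\qquad p_2=\frac{d+w}{n-1},
\end{equation}
and call $w$ the \emph{window}. It measures the precision lost in passing between the models. For $\log n\ll d\le n/2$, the extreme degrees of a binomial random graph differ from the mean by $\Theta(\sqrt{d\log n})$, so no coupling has a window of smaller order.

This loss hides the finer results about $\G(n,p)$. For example, the chromatic number of a dense binomial random graph is about $n/(2\log_{1/(1-p)}n)$. The best possible coupling thus leaves an uncertainty of about $\sqrt{n/\log n}$ colours. That exceeds the entire spread of $\chi(\G(n,1/2))$, which is $O(\sqrt n/\log n)$; see~\cite{Scott}. However, the obstruction comes from properties that count the edges at a vertex, and colourability does not appear to do so.

\begin{question}\label{q:main}
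How closely do $\G(n,d)$ and $\G(n,p)$ agree on properties which can be verified by looking at few pairs at each vertex?
\end{question}

In this paper, we answer Question~\ref{q:main}. If a property is verified by exhibiting a subgraph of bounded degree, then the window is $O(\log n)$, however large $d$ is. For colourability it is $O(\log^2n)$.

\subsection{Discussion of the previous work}

Kim and Vu~\cite{KV} obtained the containment $\low\subseteq G$ for $d$ up to about $n^{1/3}$, and Dudek, Frieze, Ruci\'nski and \v Sileikis~\cite{DFRS} obtained it for $d=o(n)$. The first two-sided sandwich is due to Gao, Isaev and McKay~\cite{GIM}. They treated $d\gg n/\sqrt{\log n}$, included near-regular sequences, and translated many graph parameters and thresholds to first order. The range of $d$ was extended in~\cite{KRRS,GIM2} and completed in~\cite{BIM}. The last paper also conjectures that a coupling exists as soon as the extreme degrees permit it. All of these results, and that conjecture, are subject to the barrier $\sqrt{d\log n}$.

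The asymptotic value of $\chi(\G(n,d))$ for growing $d$ was found in~\cite{CFRR,KSVW}, and two-point concentration for $d=o(n^{1/5})$ was proved in~\cite{BK}. For dense binomial random graphs, Heckel~\cite{Heckel} and Heckel and Riordan~\cite{HR} showed that the chromatic number has polynomially large fluctuations for infinitely many $n$. For the reason given above, a coupling cannot transfer this to $\G(n,d)$.

\subsection{Sandwich theorem}

All graphs have vertex set $[n]$ and are identified with their edge sets. The sequence $\dvec$ is always graphical, $d$ is its average, and
\[
p=\frac d{n-1},\qquad D=\min\{d,\,n-1-d\}>0,\qquad r=\max_jd_j-\min_jd_j .
\]
We begin with the simplest case of our result.

\begin{theorem}\label{t:simple}
For every $K>0$ there is $C>0$ with the following property. Let $\cF$ be any family of graphs on $[n]$ of maximum degree at most $\varDelta$, where $\varDelta\ge1$, and let $\cP$ be the property of containing a member of $\cF$. If $w=C\varDelta\log n\le D/2$, then
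\begin{equation}\label{e:simple}
\Pr(\G(n,p_1)\in\cP)-n^{-K}\le\Pr(\G(n,d)\in\cP)\le\Pr(\G(n,p_2)\in\cP)+n^{-K}.
\end{equation}
\end{theorem}

There is no restriction on the number of graphs in $\cF$ or on their sizes. The window $\varDelta\log n$ is below $\sqrt{d\log n}$ when $\varDelta^2\log n\le d$. Proposition~\ref{p:tight} shows that its order is optimal for all such $d\le(n-1)/2$.

In the general theorem, a property may also be verified by non-edges.

\begin{Definition}
A certificate is a pair $H=(H^+,H^-)$ of edge-disjoint graphs. A graph $G$ satisfies $H$ if $H^+\subseteq G$ and $H^-\cap G=\emptyset$. The width of $H$ is
\[
\max_v\,\bigl((1-p)\deg_{H^+}(v)+p\deg_{H^-}(v)\bigr).
\]
A property has width at most $k$ if it is the property of satisfying at least one member of some family of certificates of width at most $k$.
\end{Definition}

Non-edges are cheap in a sparse graph. For instance, a proper colouring with classes of size $O(p^{-1}\log n)$ is a certificate of width $O(\log n)$. We identify properties with their indicator functions.

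For a family $\cH$ of certificates and graphs $A,B$, put $\cH(A,B)=1$ if $H^+\subseteq A$ and $H^-\cap B=\emptyset$ for some $H\in\cH$, and put $\cH(A,B)=0$ otherwise. Write $\cH(G)=\cH(G,G)$. Take independent uniform variables $U_e\in[0,1]$, one for each pair $e$ of vertices. The \emph{binomial pair} with centre $(p_e)$ and radius $\eps$ is
\[
\low=\{e:U_e<p_e-\eps\},\qquad \up=\{e:U_e<p_e+\eps\},
\]
where $p_e\pm\eps\in[0,1]$. If we had $\low\subseteq G\subseteq\up$, then $\cH(\low,\up)\le\cH(G)\le\cH(\up,\low)$ would follow. Our main theorem says that these inequalities hold in expectation at radii for which the containment is impossible.

\begin{theorem}\label{t:main}
For every $K>0$ there is $C>0$ with the following property. Let $G\sim\G(n,\dvec)$, let $k\ge1$, and let $\cH$ be a family of certificates of width at most $k$. Let $(\low,\up)$ be a binomial pair of radius $w/(n-1)$, where $w\le D/2$. Then
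\begin{equation}\label{e:main}
\E\cH(\low,\up)-n^{-K}\le\E\cH(G)\le\E\cH(\up,\low)+n^{-K}
\end{equation}
in each of the following cases.
\begin{itemize}
\item[(a)] The centre is $p_{uv}=(d_u+d_v-d)/(n-1)$, and $w\ge C(k\log n+r^2/D)$.
\item[(b)] The centre is constant and equal to $p$, the family $\cH$ is closed under permutations of the vertices, and $w\ge Ck(1+r^2/D)\log n$.
\end{itemize}
\end{theorem}

Theorem~\ref{t:simple} is part (a) with $r=0$ and $H^-=\emptyset$. In part (b), a spread of up to $\sqrt D$ in the degrees costs only a constant factor, whereas a coupling would need a window at least of order $r$.

We can also combine properties. A \emph{$(k,h,S)$-circuit} is a Boolean circuit whose inputs are properties of width at most $k$. It has NOT gates, and AND and OR gates of unbounded fan-in. There are at most $S$ gates and inputs in total, and at most $h$ AND or OR gates on any path.

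\begin{theorem}\label{t:circuit}
For all $K,h$ there is $C>0$ such that \eqref{e:simple} holds for every increasing property $\cP$ computed by a $(k,h,S)$-circuit, provided $k\ge1$, $S\ge n$ and $w=Ck(\log S)^{h+2}\le D/2$.
\end{theorem}

This gives a polylogarithmic window for any upper bound on the diameter, for Hamilton-connectedness, and for every increasing property expressed by a fixed first-order sentence.

\begin{Remark}
Some restriction on the property is necessary, as the minimum degree shows. Our theorems do not cover parameters such as the maximum cut, whose certificates have large width. We also do not claim that the factor $\log n$ is needed in the left inequality of~\eqref{e:simple}.
\end{Remark}

Section~\ref{s:replace} reduces the theorems to an estimate for a single edge, and Section~\ref{s:translate} contains the applications. The theorems are deduced from that estimate in Section~\ref{s:edge}. The estimate itself is proved in Sections~\ref{s:switch}--\ref{s:app}. Implicit constants may depend on $K$ and $h$, but not on the constant $C$ being chosen.

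\section{From edge probabilities to sandwiching}\label{s:replace}

\subsection{The replacement procedure}

We take $G$ and $(\low,\up)$ to be independent, and turn the first into the second one pair at a time. Call a pair \emph{present} if it lies in $\low$, \emph{absent} if it lies outside $\up$, and \emph{free} otherwise. In $\cH(\up,\low)$ a free pair may serve in either $H^+$ or $H^-$. In $\cH(\low,\up)$ it may serve in neither.

\begin{lemma}\label{l:replace}
Let $G$ be any random graph, and let $(\low,\up)$ have centre $(p_e)$ and radius $\eps$. Suppose that, for every pair $e$ and all properties $f,g$ of width at most $k$ which do not depend on $e$, the event $\cE=\{f(G)=1,\ g(G)=0\}$ satisfies
\begin{equation}\label{e:edge}
\bigl|\Pr(e\in G,\ \cE)-p_e\Pr(\cE)\bigr|\le\eps\Pr(\cE)+\delta .
\end{equation}
Then \eqref{e:main} holds, with $n^2\delta$ in place of $n^{-K}$, for every family $\cH$ of width at most $k$.
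\end{lemma}

\begin{proof}
Fix one of the two conventions for free pairs. Go through the pairs in a fixed order, replacing the status of each pair in $G$ by its status in $(\low,\up)$. When $e$ is reached, condition on the variables $U_{e'}$ of the earlier pairs.

Let $f_1,f_0,f_*$ indicate that some certificate is satisfied when $e$ is made present, absent or free, respectively. These are functions of $G$ which do not depend on $e$. Each has width at most $k$, since it arises by discarding some certificates and deleting pairs from the others. Write $G_e$ for the indicator of $e\in G$. The expectation before the step, minus the expectation after it, equals
\[
\E\bigl[(G_e-p_e+\eps)(f_1-f_*)\bigr]+\E\bigl[(p_e-G_e+\eps)(f_0-f_*)\bigr].
\]
If free pairs serve in neither role, then $f_1-f_*$ and $f_0-f_*$ are indicators of events of the form $\cE$. By \eqref{e:edge}, each term is then at least $-\delta$. If free pairs serve in both roles, the same is true of $f_*-f_1$ and $f_*-f_0$, and each term is at most $\delta$. Now sum over the $\binom n2$ steps.
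\end{proof}

\subsection{Proof techniques for the edge probability estimate}

Replacing one variable at a time is Lindeberg's method, and McDiarmid~\cite{McD} used it to compare random graph models. Condition \eqref{e:edge} takes the place of the question in~\cite{GIM} about the edges of a random factor. A coupling has to condition on everything it has exposed. The exposed degrees fluctuate, and this moves the edge probabilities by a relative amount of order $d^{-1/2}$. In \eqref{e:edge} we condition only on the event that $e$ is pivotal. We will show that, for $d\le n/2$, the relative change is then $O(k\log n/d)$.

We use the switching method~\cite{McKay}, with the switchings on six vertices of McKay and Wormald~\cite{MW}. As in~\cite{BIM}, accurate counts are needed only for typical graphs. The main task is to show that few switchings through $e$ change a given property. If the property holds, this is clear, since few switchings touch a given certificate. If it fails and many switchings would create it, we perform about $\log n$ of them at once. The certificates of the resulting graph then tell us how to undo them, and this shows that the original graph belongs to a very small set. The argument is inspired by Razborov's encoding proof of H\aa stad's switching lemma (see~\cite{Beame}) and by the sampling bounds of Clarkson and Shor~\cite{CS}. For circuits we use H\aa stad's lemma itself, after a local resampling similar to that of Bauerschmidt, Knowles and Yau~\cite{BKY}.

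\section{Translation from $\G(n,p)$ to $\G(n,\dvec)$}\label{s:translate}

\subsection{Translation of graph parameters}

\begin{theorem}[Chromatic number]\label{t:chi}
Fix $K>0$ and $c<1$. Let $1\le d\le cn$, and let $p_0\in[0,1]$ satisfy $|p_0n-d|\le\log n$. There is a coupling such that, with probability $1-O(n^{-K})$,
\[
\bigl|\chi(\G(n,\dvec))-\chi(\G(n,p_0))\bigr|=O\bigl((1+r^2/d)\log^3n\bigr).
\]
In particular, the difference is $O(\log^3n)$ for random regular graphs.
\end{theorem}

\begin{proof}
Here $D=\Theta(d)$. Let $G\sim\G(n,\dvec)$, $\delta=n^{-K-1}$ and $w=C'(1+r^2/d)\log^2n$, where $C'=C'(K,c)$ is large. If $w>D/2$, then $d=O(w)$ and $r\le d+r^2/d=O(w)$. In that case both graphs have maximum degree $O(w)$ with probability $1-O(\delta)$, and we are done. So assume $w\le D/2$. Let $(\low,\up)$ have centre $p$ and radius $w/(n-1)$, and put $G_0=\{e:U_e<p_0\}$. Then $\low\subseteq G_0\subseteq\up$.

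Put $s=\lceil8p^{-1}\log n\rceil$. If $H^-$ is a union of disjoint cliques of order at most $s+1$, then $(\emptyset,H^-)$ has width at most $9\log n$. The expected number of independent sets of size $s+1$ in $\low$ is at most $(ne^{-p_1s/2})^{s+1}\le n^{-s-1}$. By Theorem~\ref{t:main}(b), the graph $G$ also has no such set, with probability $1-O(\delta)$. Now apply Theorem~\ref{t:main}(b) to the $t$-colourings whose classes have size at most $s$. For every $t$ we get
\begin{equation}\label{e:chi}
\Pr(\chi(\up)\le t)-O(\delta)\le\Pr(\chi(G)\le t)\le\Pr(\chi(\low)\le t)+O(\delta).
\end{equation}

Next, condition on $\low$, assume that it has no independent set of size $s+1$, and fix an optimal colouring of it. There are at most $ns$ monochromatic pairs. They lie in $\up$ independently, each with probability $O(w/n)$. With probability $1-O(\delta)$, the monochromatic edges of $\up$ therefore cover a set $W$ of $O(ws)$ vertices.

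Recall that a binomial variable with mean $\mu$ is at least $t\ge6\mu$ with probability at most $2^{-t}$. By a union bound, with probability $1-O(\delta)$ every set of $m$ vertices spans at most $m(3p_2m+\log^2n)$ edges of $\up$, for all $m$. So $\up[W]$ is $O(w\log n)$-degenerate. Giving $W$ new colours shows that $\chi(\up)\le\chi(\low)+b$ for an integer $b=O(w\log n)$, with probability $1-O(\delta)$. With \eqref{e:chi}, this gives
\[
\Pr(\chi(G_0)\le t-b)-O(\delta)\le\Pr(\chi(G)\le t)\le\Pr(\chi(G_0)\le t+b)+O(\delta).
\]
Couple $\chi(G)$ and $\chi(G_0)$ by their quantiles. Summing over $t\le n$, they differ by more than $b$ with probability $O(n\delta)$.
\end{proof}

\begin{corollary}[Non-concentration]
Fix $p_0\in(0,1)$ and $c<1/2$, and let $d=p_0n+O(1)$ with $dn$ even. If $\chi(\G(n,d))$ a.a.s.\ lies in a deterministic interval $I_n$, then $I_n$ has length greater than $n^c$ for infinitely many $n$.
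\end{corollary}

\begin{proof}
The same statement for $\G(n,p_0)$, for every $c<1/2$, is \cite[Theorem 5]{HR}. By Theorem~\ref{t:chi}, enlarging $I_n$ by $O(\log^3n)$ gives an interval which a.a.s.\ contains $\chi(\G(n,p_0))$.
\end{proof}

The next result needs no monotonicity. Call an integer-valued function $Z$ on graphs \emph{$k$-certifiable} if it has the following two properties. Changing one pair changes $Z$ by at most $1$. Every graph $G$ satisfies a certificate of width at most $k$ which forces $Z\ge Z(G)$. An example is the maximum number of vertex-disjoint induced copies of a given graph on $k$ vertices, where $k$ may grow with $n$.

\begin{theorem}[Certifiable parameters]
Let $Z$ be $k$-certifiable, where $k\ge1$ and $D\ge Ck\log n$ for a large constant $C$. There is a coupling with
\[
\E\bigl|Z(\G(n,d))-Z(\G(n,p))\bigr|=O\Bigl(\frac{k^2\log n}{p(1-p)}\Bigr).
\]
\end{theorem}

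\begin{proof}
Apply Theorem~\ref{t:main}(a), with $K=3$ and radius $\eps=O(k\log n/n)$, to the family $\cH_t$ of all certificates of width at most $k$ that force $Z\ge t$. Let $Z^-$ and $Z^+$ be the largest $t$ with $\cH_t(\low,\up)=1$ and $\cH_t(\up,\low)=1$, respectively. For $G_0=\{e:U_e<p\}$ we have $Z^-\le Z(G_0)\le Z^+$. Under the quantile coupling, the expected difference is
\[
\sum_t\bigl|\Pr(Z(\G(n,d))\ge t)-\Pr(Z(G_0)\ge t)\bigr|\le\E(Z^+-Z^-)+1 .
\]
Every certificate of width at most $k$ has $|H^+|/p+|H^-|/(1-p)\le b$, where $b=kn/(2p(1-p))$. Given $G_0$, an edge is free with probability $\eps/p$, and a non-edge with probability $\eps/(1-p)$. Deleting a pair from a certificate lowers the forced value by at most $1$. Hence $\E Z^-\ge\E Z(G_0)-\eps b$.

Also, $Z^+$ is the maximum of $Z(G')$ over $\low\subseteq G'\subseteq\up$. Let $Z^1_e$ and $Z^0_e$ be its values when $e$ is made present and absent. The derivative of $\E Z^+$ with respect to the radius is $\sum_e\E|Z_e^1-Z_e^0|$. Let $H$ be the certificate of a maximiser $G'$. Every present $e$ with $Z^1_e>Z^0_e$ lies in $H^+$, and every absent $e$ with $Z^0_e>Z^1_e$ lies in $H^-$. So, at radii up to $\eps$, the derivative is at most $\E|H^+|/(p-\eps)+\E|H^-|/(1-p-\eps)\le2b$. Thus $\E Z^+\le\E Z(G_0)+2\eps b$.
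\end{proof}

\subsection{Translation of phase transitions}

By Theorem~\ref{t:simple}, every quantile of the threshold for containing a graph of maximum degree $\varDelta$ is the same in the two models, up to an additive $O(\varDelta\log n)$ in the degree. For percolation we need no assumption on certificates.

\begin{theorem}[Percolation]
Let $G_q$ be obtained from $\G(n,d)$ by keeping each edge independently with probability $q$. Let $w=C(qd+\log n)\log n\le D/2$, where $C=C(K)$ is large. For every increasing property $\cP$,
\[
\Pr(\G(n,qp_1)\in\cP)-n^{-K}\le\Pr(G_q\in\cP)\le\Pr(\G(n,qp_2)\in\cP)+n^{-K}.
\]
\end{theorem}

\begin{proof}
Percolation is intersection with an independent $Y\sim\G(n,q)$. For some $\varDelta=O(qd+\log n)$, all three graphs have maximum degree at most $\varDelta$ with probability $1-O(n^{-K-1})$. Condition on $Y$, and apply Theorem~\ref{t:simple}, with exponent $K+1$, to the subgraphs of $Y$ which lie in $\cP$ and have maximum degree at most $\varDelta$.
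\end{proof}

\section{The edge probability theorem and proof of Theorem~\ref{t:main}}\label{s:edge}

\subsection{The probability of a pivotal edge}

\begin{theorem}[The edge probability theorem]\label{t:edge}
For all $K,h$ there is $C>0$ with the following property. Let $G\sim\G(n,\dvec)$ and $k\ge1$, and let $f,g$ be properties which do not depend on $e=uv$. Assume one of the following.
\begin{itemize}
\item[(a)] Both have width at most $k$, and $w=C(k\log n+r^2/D)$.
\item[(b)] Both are computed by $(k,h,S)$-circuits, $S\ge n$, and $w=C(k(\log S)^{h+2}+r^2/D)$.
\end{itemize}
If $w\le D/2$, then \eqref{e:edge} holds with $p_e=(d_u+d_v-d)/(n-1)$, $\eps=w/(n-1)$ and $\delta=n^{-K}$.
\end{theorem}

Before deducing the main theorems, we show that the resulting window cannot be improved.

\begin{proposition}\label{p:tight}
Let $n$ be large, let $\varDelta$ be a positive integer with $\varDelta^2\log n\le d\le(n-1)/2$, and let $w=\varDelta\log n/2000$. There is a family $\cF$ of graphs of maximum degree at most $\varDelta$ such that, with $\cP$ as in Theorem~\ref{t:simple},
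\[
\Pr(\G(n,d)\in\cP)-\Pr(\G(n,p_2)\in\cP)\ge n^{-2}.
\]
If $d\le n^{1/20}$, the difference can be made $1-o(1)$.
\end{proposition}

\begin{proof}
We choose $\cF$ at random and bound the expected difference. Let $\lambda=\frac1{20}\log n$, so that $w=\varDelta\lambda/100$. For each vertex $v$, mark each star with centre $v$ and $\varDelta$ edges, independently, with probability $1-\exp(-\lambda/\binom d\varDelta)$. Say that $v$ \emph{fails} if the graph contains none of its marked stars. A vertex of degree $s$ fails with probability $\exp(-\lambda\binom s\varDelta/\binom d\varDelta)$. In $\G(n,d)$ this is $a=e^{-\lambda}$. Let $b$ be the probability of failure in $\G(n,p_2)$.

For $Y\sim\Bin(n-1,p_1)$, the bounds $2\varDelta\le w\le d/\varDelta$ give
\[
\E\binom Y\varDelta\Big/\binom d\varDelta\le\Bigl(\frac{d-w}{d-\varDelta}\Bigr)^{\varDelta}\le1-\frac{\varDelta w}{4d}.
\]
The relative entropy of $\Bin(n-1,p_1)$ with respect to $\Bin(n-1,p_2)$ is at most
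\[
\frac{(n-1)(p_2-p_1)^2}{p_2(1-p_2)}\le\frac{12w^2}{d}.
\]
Changing measure and using Jensen's inequality, we obtain
\[
\log b\ge-\lambda+\frac{\lambda\varDelta w}{4d}-\frac{12w^2}d=-\lambda+\frac{13w^2}d .
\]
Hence $b\ge a(1+1/d)\ge a+n^{-2}$. Taking $\cF$ to be the marked stars at one vertex proves the first claim.

Now let $d\le n^{1/20}$, and fix $m=\lfloor n^{1/4}\rfloor$ centres. Let $\cF$ consist of the unions of at least $m-ma(1+\frac1{2d})$ vertex-disjoint marked stars at these centres. Since $m^2d^2=o(n)$, in both models the neighbourhoods of the centres are a.a.s.\ disjoint and contain no centre. By symmetry, their joint law is within $o(1)$ in total variation of that of $m$ independent neighbourhoods. So the numbers of failing centres are within $o(1)$ in total variation of $\Bin(m,a)$ and $\Bin(m,b)$. As $ma/d^2\to\infty$, Chebyshev's inequality gives the second claim.
\end{proof}

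\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:circuit}}

Theorem~\ref{t:main}(a) follows from Lemma~\ref{l:replace} and Theorem~\ref{t:edge}(a) with exponent $K+2$.

For Theorem~\ref{t:circuit}, replace the pairs of $G$ one at a time by those of $\G(n,p_i)$, where $i=1$ or $2$. The step at $e$ decreases the probability of $\cP$ by $\E[(G_e-p_i)(f_1-f_0)]$. Here $f_0\le f_1$ are restrictions of $\cP$, so they are computed by $(k,h,S)$-circuits. By Theorem~\ref{t:edge}(b), the decrease is at least $-n^{-K-2}$ for $i=1$ and at most $n^{-K-2}$ for $i=2$. Summing over $e$ proves the theorem.

For Theorem~\ref{t:main}(b) we need a lemma about independent edges. Its proof is also the model for Section~\ref{s:switch}. We write $\oplus$ for symmetric difference.

\begin{lemma}\label{l:product}
Let $p\le1/2$, and let $X$ have independent edges with probabilities $q_e\in[p/2,3p/2]$. Give a pair $e$ the weight $\omega_e(X)=1-q_e$ if $e\in X$, and $\omega_e(X)=q_e$ otherwise. Let $f$ have width at most $k$ and let $y$ be a vertex. Let $s(X)$ be the total weight of the pairs $e\ni y$ with $f(X\oplus e)\ne f(X)$. Then $\Pr(s(X)\ge32kj)\le4^{-j}$ for every integer $j\ge1$.
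\end{lemma}

\begin{proof}
If $X$ satisfies a certificate $H$ of width at most $k$, then the pairs of $H$ at $y$ have total weight at most $2k$. So $s(X)\le2k$ whenever $f(X)=1$.

Suppose that $f(X)=0$ and $s(X)\ge32kj$. For each pair $e$ counted by $s(X)$, fix a certificate $H_e$ for $f$ satisfied by $X\oplus e$. It uses $e$, and its other pairs at $y$ agree with $X$. Thus its pairs at $y$ have total weight at most $2k+1\le3k$ in $X$. Say that $e$ and $e'$ \emph{conflict} if $H_e$ uses $e'$ or $H_{e'}$ uses $e$. On weighted average, the pairs in conflict with $e$ have weight at most $6k$. By Markov's inequality, the pairs for which this weight is at most $12k$ have total weight at least $16kj$.

Choose $j$ of these pairs in turn, avoiding conflicts. After $i$ choices, the available weight is at least $16kj-12ki\ge16k(j-i)$. So the conflict-free sets $P$ of size $j$ satisfy
\[
\sum_P\prod_{e\in P}\omega_e(X)\ge(16k)^j.
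\]
Each such set has $f(X\oplus Q)=1$ for all nonempty $Q\subseteq P$.

Now fix $X'=X\oplus P$ and recover $P$ one pair at a time. If $Q\subsetneq P$ has been found, then $X'\oplus Q$ satisfies a certificate for $f$. Take the first one in some fixed order. As $X$ does not satisfy it, it uses a pair of $P\setminus Q$. The options for the next pair thus have total weight at most $2k$ in $X'$. Hence $\sum_P\prod_{e\in P}\omega_e(X')\le(2k)^j$, summed over the sets $P$ which lead to $X'$. Finally, $\Pr(X)\prod_{e\in P}\omega_e(X)=\Pr(X')\prod_{e\in P}\omega_e(X')$. Summing this identity over all $(X,P)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
By complementation, assume $p\le1/2$. Apply part (a) with exponent $K+1$ and radius $\eps=O(k\log n+r^2/d)/n$. For large $C$ we have $\eps\le p/100$ and $r\le d/100$. The binomial pair in part (a) can be written as $(X\setminus R,X\cup R)$. Here $R\sim\G(n,2\eps)$, and $X$ is an independent graph whose edges are independent with probabilities $p'+\xi_u+\xi_v$, where
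\[
p'=\frac{p-\eps}{1-2\eps},\qquad \xi_u=\frac{d_u-d}{(n-1)(1-2\eps)} .
\]
Since $\cH$ is closed under permutations, we may replace each $\xi_u$ by $\xi_{\tau(u)}$, where $\tau$ is a uniform random permutation.

We claim that $X$ now satisfies \eqref{e:edge} with centre $p'$, radius $\eps'=O(kr^2\log n/(dn))$ and $\delta=n^{-K-3}$. Let $\phi(\tau)=\Pr(\cE\mid\tau)$. Then
\[
\Pr(uv\in X,\ \cE)-p'\Pr(\cE)=\E\bigl[(\xi_{\tau(u)}+\xi_{\tau(v)})\phi(\tau)\bigr].
\]
Let $y$ be a uniform random vertex, and obtain $\tau'$ from $\tau$ by exchanging its values at $u$ and $y$. The numbers $\xi_z$ sum to zero, so
\begin{equation}\label{e:swap}
\E[\xi_{\tau(u)}\phi(\tau)]=\tfrac12\E\bigl[(\xi_{\tau(u)}-\xi_{\tau(y)})(\phi(\tau)-\phi(\tau'))\bigr].
\end{equation}

Interpolate linearly between the edge probabilities given by $\tau$ and by $\tau'$. Let $\psi(t)$ be the probability of $\cE$ at time $t\in[0,1]$. Only pairs at $u$ or $y$ are affected, each at rate $O(r/n)$. If such a pair $e$ has current probability $q_e$, then
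\[
q_e(1-q_e)\Pr(e\text{ is pivotal for }\cE)=\E\bigl[\omega_e(X)\,1_{\cE}\,1_{\{e\text{ is pivotal for }\cE\}}\bigr].
\]
A pair pivotal for $\cE$ is pivotal for $f$ or for $g$. Apply Lemma~\ref{l:product} to $f$ and $g$, at $u$ and at $y$, with $j$ a large multiple of $\log n$. This gives $|\psi'|\le\gamma(\psi+n^{-K-4})$, where $\gamma=O(rk\log n/d)$. So $\psi+n^{-K-4}$ changes by a factor of at most $e^\gamma$, and
\[
|\phi(\tau)-\phi(\tau')|\le\gamma\bigl(\phi(\tau)+\phi(\tau')+n^{-K-4}\bigr).
\]
Therefore \eqref{e:swap} is $O(r\gamma/n)(\Pr(\cE)+n^{-K-4})$. The same holds for $v$, and the claim follows.

Condition on $R$. The functions $\cH(A\setminus R,B\cup R)$ and $\cH(A\cup R,B\setminus R)$ of $(A,B)$ come from families of width at most $k$. The first family omits the certificates that use a pair of $R$, and the second deletes $R$ from every certificate. Apply the lower bound of Lemma~\ref{l:replace} to the first and the upper bound to the second. We obtain \eqref{e:main} for $(X^L\setminus R,X^U\cup R)$, where $(X^L,X^U)$ has centre $p'$ and radius $\eps'$. This is a binomial pair with centre $p$ and radius $\eps+(1-2\eps)\eps'\le w/(n-1)$. Increasing the radius only weakens \eqref{e:main}.
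\end{proof}

\section{Switchings}\label{s:switch}

In this section we prove Theorem~\ref{t:edge}. Complementation exchanges $p$ with $1-p$ and $H^+$ with $H^-$, so we may assume $d\le(n-1)/2$. Since $w\le d/2$ and $C$ is large, $n$ is large, and $k\log n/d$ and
\[
\eta=\frac{\log n}d+\frac{r^2}{d^2}
\]
are smaller than any constant that we need. In particular, $r\le d/100$.

Fix $e=uv$. For an integer $i$, let $\varOmega_i$ be the set of graphs not containing $e$ in which $u$ and $v$ have degrees $d_u-i$ and $d_v-i$, and every other vertex $y$ has degree $d_y$. Then $G\setminus\{e\}$ is uniform on $\varOmega=\varOmega_0\cup\varOmega_1$, and it lies in $\varOmega_1$ exactly when $e\in G$.

Let $F\in\varOmega_i$. A tuple $\pi=(a_1,a_2,a_3,a_4)\in[n]^4$ is
\begin{itemize}
\item a \emph{$+$candidate} of $F$ if $ua_1,a_2a_3,a_4v\in F$;
\item a \emph{$-$candidate} of $F$ if $a_1a_2,a_3a_4\in F$.
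\end{itemize}
The listed pairs are its \emph{old} pairs. The other consecutive pairs of $u,a_1,a_2,a_3,a_4,v$ are its \emph{new} pairs. A candidate is a \emph{switching} if these six vertices are distinct and no new pair lies in $F$. In that case $F\oplus\pi$ is obtained by replacing the old pairs with the new ones. For a sign $\sigma=\pm$, a $\sigma$-switching takes $\varOmega_i$ to $\varOmega_{i\pm1}$, and it is a $(-\sigma)$-switching of the resulting graph.

Two candidates are \emph{disjoint} if their tuples have no common entry. Performing a switching does not alter any pair of a candidate disjoint from it. A candidate \emph{clashes} with a certificate $H$ if one of its old pairs lies in $H^+$ or one of its new pairs lies in $H^-$. If $F$ satisfies $H$, then a switching of $F$ changes a pair of $H$ exactly when it clashes with $H$.

Put $T^+=nd^3$ and $T^-=n^2d^2$. The numbers of $+$candidates and $-$candidates of $F\in\varOmega_i$ are $(d_u-i)(d_v-i)(nd-2i)$ and $(nd-2i)^2$. They depend only on $i$. For $i\in\{0,1\}$ they lie in $[T^\pm/2,2T^\pm]$.

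\subsection{Counting switchings}

\begin{lemma}\label{l:clash}
There is an absolute constant $C_0\ge1$ such that the following holds with $\theta=C_0k/d$. Let $F\in\varOmega_i$, where $|i|\le d/2$. Let $H$ be any certificate of width at most $k$, and let $W$ be a set of at most four vertices. Then at most $\theta T^\sigma$ of the $\sigma$-candidates of $F$ clash with $H$ or have an entry in $W$.
\end{lemma}

\begin{proof}
The maximum degrees of $F$, $H^+$ and $H^-$ are at most $2d$, $2k$ and $kn/d$. Up to reversal of the path, the possible clashes are counted as follows.
\[
\begin{array}{ll@{\qquad\quad}ll}
\multicolumn{2}{c}{\sigma=+}&\multicolumn{2}{c}{\sigma=-}\\[0.5ex]
ua_1\in H^+:&2k\cdot2nd\cdot2d & a_1a_2\in H^+:&2kn\cdot2nd\\
a_2a_3\in H^+:&2d\cdot2kn\cdot2d & ua_1\in H^-:&(kn/d)\cdot2d\cdot2nd\\
a_1a_2\in H^-:&2d\cdot(kn/d)\cdot(2d)^2 & a_2a_3\in H^-:&n\cdot(kn/d)\cdot(2d)^2
\end{array}
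\]
Each bound is $O(kT^\sigma/d)$. For either sign, prescribing one entry leaves $O(nd^2)=O(T^\sigma/d)$ candidates.
\end{proof}

\begin{lemma}\label{l:count}
For all but $n^{-K-1}|\varOmega|$ graphs $F\in\varOmega$, and for both signs, the number of $\sigma$-switchings of $F$ is $(1+O(\eta))M^\sigma$, where
\[
M^+=\frac{d_ud_v\,d\,(n-d)^2}n,\qquad M^-=\frac{(n-d_u)(n-d_v)\,d^2(n-d)}n .
\]
\end{lemma}

The proof is in Section~\ref{s:app}. We call these graphs \emph{typical}. A typical graph has at least $T^\sigma/10$ switchings of each sign $\sigma$. Moreover,
\begin{equation}\label{e:ratio}
\frac{M^+}{M^-}=\frac{d_ud_v/d}{(n-d_u)(n-d_v)/(n-d)}=(1+O(\eta))\frac{p_e}{1-p_e}.
\end{equation}
Indeed, the numerator is $d_u+d_v-d+O(r^2/d)$, and the denominator is $n-(d_u+d_v-d)+O(r^2/n)$.

\subsection{Few switchings change a property}

A switching $\pi$ of $F$ is \emph{sensitive} for $f$ if $f(F\oplus\pi)\ne f(F)$. Let $s_f^\sigma(F)$ be the number of sensitive $\sigma$-switchings.

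\begin{lemma}\label{l:sens}
Let $f$ have width at most $k$, and let $j$ be an integer with $1\le j\le1/(40\theta)$. Put $\beta=320j\theta$. For each $\sigma$, the set $\cB$ of typical $F\in\varOmega$ with $s_f^\sigma(F)\ge\beta T^\sigma$ has size at most $2^{-j}|\varOmega|$.
\end{lemma}

\begin{proof}
All graphs below lie in some $\varOmega_i$ with $|i|\le j+1\le d/2$, so Lemma~\ref{l:clash} applies to them. If $f(F)=1$, then every sensitive switching clashes with a fixed certificate of $F$, and $s^\sigma_f(F)\le\theta T^\sigma$. Hence $f(F)=0$ for all $F\in\cB$.

\smallskip\noindent\emph{Performing $j$ sensitive switchings.}
Let $F\in\cB$. For each sensitive $\sigma$-switching $\pi$, fix a certificate $H_\pi$ for $f$ satisfied by $F\oplus\pi$. Draw an arc from $\pi$ to each sensitive $\pi'$ which clashes with $H_\pi$ or is not disjoint from $\pi$. This includes a loop at $\pi$. All out-degrees are at most $\theta T^\sigma$. So at least half of the sensitive switchings have at most $4\theta T^\sigma$ in-neighbours and out-neighbours together.

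Choose $j$ of these in turn, with no arcs between them. At each step there are at least $\beta T^\sigma/2-4j\theta T^\sigma\ge\beta T^\sigma/4$ options. We obtain at least $(\beta T^\sigma/4)^j/j!$ sets $P$, each consisting of $j$ disjoint switchings. If $\pi\in Q\subseteq P$, then $F\oplus Q$ satisfies $H_\pi$. Therefore
\begin{equation}\label{e:cube}
f(F)=0,\qquad f(F\oplus Q)=1\quad\text{for all nonempty }Q\subseteq P .
\end{equation}
Let $\cB'$ be the set of all graphs $F\oplus P$ obtained in this way.

\smallskip\noindent\emph{Undoing them.}
Fix $F'\in\cB'$ and an ordering of the certificates for $f$. We count the sets $P$ that lead to $F'$. Suppose that $Q\subsetneq P$ is known. By \eqref{e:cube}, the graph $F'\oplus Q=F\oplus(P\setminus Q)$ satisfies a certificate. Let $H$ be the first one. Since $F$ does not satisfy $H$, some member of $P\setminus Q$ is a $(-\sigma)$-switching of $F'\oplus Q$ that clashes with $H$. There are at most $\theta T^{-\sigma}$ such switchings, and they are determined by $F'$ and $Q$. Repeating this $j$ times gives
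\begin{equation}\label{e:first}
|\cB|\,\frac{(\beta T^\sigma/4)^j}{j!}\le|\cB'|\,(\theta T^{-\sigma})^j .
\end{equation}

\smallskip\noindent\emph{Bounding $|\cB'|$.}
For each $F'\in\cB'$, fix one representation $F'=F\oplus P$. Choose a sequence of $j$ switchings of $F$ of sign $-\sigma$, disjoint from each other and from the members of $P$. Since $F$ is typical, each step has at least $T^{-\sigma}/10-2j\theta T^{-\sigma}\ge T^{-\sigma}/20$ options. These are also switchings of $F'$, and performing them on $F'$ gives a graph $F''\in\varOmega$. The sequence consists of $\sigma$-candidates of $F''$, and together with $F''$ it determines $F'$. Hence
\begin{equation}\label{e:second}
|\cB'|\,(T^{-\sigma}/20)^j\le|\varOmega|\,(2T^\sigma)^j .
\end{equation}
By \eqref{e:first} and \eqref{e:second}, we have $|\cB|/|\varOmega|\le j!\,(160\theta/\beta)^j\le2^{-j}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:edge}}

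In case (a), take $j=\lceil(K+1)\log_2n\rceil$ in Lemma~\ref{l:sens}, so that $\beta=O(k\log n/d)$. In case (b), use Lemma~\ref{l:circuit} below, with $\beta=O(k(\log S)^{h+2}/d)$. In both cases, all but $5n^{-K-1}|\varOmega|$ graphs in $\varOmega$ are typical and have $s_f^\sigma,s_g^\sigma\le\beta T^\sigma$ for both signs.

Since $\cE$ does not depend on $e$, we may regard it as a subset of $\varOmega$. Put $z_i=|\cE\cap\varOmega_i|/|\varOmega|$. Count the $+$switchings from $\cE\cap\varOmega_0$ to $\cE\cap\varOmega_1$. They are in bijection with the $-$switchings in the opposite direction. A switching which leaves $\cE$ is sensitive for $f$ or for $g$, and every graph in $\varOmega$ has $O(M^\sigma)$ switchings of sign $\sigma$. Therefore
\[
M^+\bigl((1+O(\eta+\beta))z_0+O(n^{-K-1})\bigr)=M^-\bigl((1+O(\eta+\beta))z_1+O(n^{-K-1})\bigr).
\]
Using \eqref{e:ratio} and the smallness of $\eta+\beta$, we get
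\[
\Pr(e\in G,\ \cE)-p_e\Pr(\cE)=(1-p_e)z_1-p_ez_0=O(\eta+\beta)\,p_ez_0+O(n^{-K-1}).
\]
Finally, $z_0\le\Pr(\cE)$, $p_e=O(d/n)$ and $(\eta+\beta)d=O(w/C)$. Taking $C$ large gives \eqref{e:edge}.\qed

\section{Circuits of bounded depth}\label{s:circuit}

A $t$-DNF is an OR of ANDs, each of at most $t$ literals, and a $t$-CNF is the negation of one. We use H\aa stad's switching lemma~\cite{Hastad} in the form given in \cite[Section 4.4]{OD}. Leave each variable of a $t$-DNF or $t$-CNF unset with probability $\gamma\le1/5$, independently, and give the others uniform random values. Then the restricted function has decision tree depth at least $t$ with probability at most $(5\gamma t)^t$.

\begin{lemma}\label{l:hastad}
Consider a circuit of depth $h$ whose inputs are $t$-DNFs, with at most $S$ gates and inputs. At a uniform random point, the probability that at least $(10t)^{h+2}$ variables are pivotal is at most $2S2^{-t}$.
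\end{lemma}

\begin{proof}
Apply $h+1$ successive random restrictions with $\gamma=1/(10t)$. An AND or OR of decision trees of depth less than $t$ is a $t$-CNF or $t$-DNF, and negation preserves decision tree depth. By induction on the levels, the output has decision tree depth less than $t$, except with probability $S2^{-t}$.

The combined restriction is given by a uniform point and an independent random set of unset variables, of density $\gamma^{h+1}$. Suppose that the point has at least $(10t)^{h+2}$ pivotal variables. The number of these left unset is binomial with mean at least $10t$, so it is at least $t$ with probability at least $1/2$. In that event the decision tree depth is at least $t$.
\end{proof}

We keep the notation of Section~\ref{s:switch} and the assumptions of Theorem~\ref{t:edge}(b). Put
\[
t=\lceil(K+5)\log_2S\rceil,\qquad m=\lfloor10^{-5}/\theta\rfloor,\qquad \beta=\frac{400(10t)^{h+2}}m .
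\]
Then $m$ is large, $m\le n$, and $\beta=O(k(\log S)^{h+2}/d)$.

\begin{lemma}\label{l:circuit}
Let $f$ be computed by a $(k,h,S)$-circuit. For each $\sigma$ and each $i\in\{0,1\}$, the set $\cB$ of typical $F\in\varOmega_i$ with $s^\sigma_f(F)\ge\beta T^\sigma$ has size at most $n^{-K-1}|\varOmega_i|$.
\end{lemma}

\begin{proof}
Choose $F\in\varOmega_i$ uniformly. Then choose a list of $2m$ independent uniform candidates of $F$, with sign $+$ in the first half and sign $-$ in the second. A position is \emph{active} if its entry is a switching disjoint from all other entries. Let $\ell$ be the smaller of the numbers of active positions in the two halves. Select $\ell$ active positions uniformly from each half, and let $I$ be the selected set.

The selected switchings generate a cube of $2^{2\ell}$ graphs, whose coordinates record the current signs of these switchings. The graph $F$ lies in its middle layer. Let $Y$ be the number of selected switchings that are sensitive for $f$. We bound $\Pr(Y\ge(10t)^{h+2})$ from both sides.

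\smallskip\noindent\emph{The position of $F$ in the cube.}
The numbers of candidates are constant on $\varOmega_i$, so all choices of $F$ and the list are equally likely. Permute the entries in the positions $I$, and perform on $F$ each switching that moves to the other half. Equally many move in each direction, so the graph stays in $\varOmega_i$. The new list is valid for the new graph and has the same active positions. Hence this action of the permutations of $I$ preserves probabilities. On each orbit the cube is fixed, and each point of its middle layer occurs $\ell!^2$ times. Conditional on the orbit, $F$ is therefore uniform on the middle layer. This layer contains a fraction at least $1/(2m+1)$ of the cube.

\smallskip\noindent\emph{Upper bound.}
On the cube, each input of the circuit is a DNF. A certificate is either satisfied nowhere, or gives a term with one literal for each selected switching that changes one of its pairs. Delete all terms with more than $t$ literals. The resulting circuit depends only on the orbit.

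We claim that this rarely changes an input at $F$ or at a neighbour of $F$. Fix an input, and fix either the point $F$ or the point $F\oplus\pi$ for one entry $\pi$ that is a switching. If the input holds there, let $H$ be its first satisfied certificate. Given $F$ and $\pi$, the other entries clash with $H$ independently, each with probability at most $2\theta$. So the probability that $t$ or more of them clash is at most $(4m\theta)^t\le2^{-t}$. Otherwise the term of $H$ is kept. A union bound and Lemma~\ref{l:hastad} now give
\begin{equation}\label{e:Yup}
\Pr\bigl(Y\ge(10t)^{h+2}\bigr)\le(2m+1)S2^{-t}+(2m+1)\cdot2S2^{-t}\le9nS2^{-t}.
\end{equation}

\smallskip\noindent\emph{Lower bound.}
Fix $F\in\cB$. An entry of sign $\sigma$ is a sensitive switching with probability at least $\beta/2$. Condition on its value. It meets another entry with probability at most $4m\theta$. The expected number of entries that meet another is at most $8m^2\theta\le10^{-4}m$. Each other entry is a switching with probability at least $1/20$, independently. By Markov's and Chebyshev's inequalities, with probability at least $1/2$ our position is active and $\ell\ge m/50$. It is then selected with probability at least $1/50$.

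The expected number of selected sensitive $\sigma$-switchings is thus at least $\beta m/200$. As this number never exceeds $m$, it is at least $\beta m/400=(10t)^{h+2}$ with probability at least $\beta/400\ge1/n$. Comparing with \eqref{e:Yup} gives $|\cB|/|\varOmega_i|\le9n^2S2^{-t}\le n^{-K-1}$.
\end{proof}

\section{Appendix}\label{s:app}

Here we prove Lemma~\ref{l:count}, under the standing assumptions of Section~\ref{s:switch}. Let $A$ be the adjacency matrix of $G\sim\G(n,\dvec)$, and let $\xvec=\dvec-d\one$. The reshuffling of two neighbourhoods in the next proof is a known device; see Cook~\cite{Cook}.

\begin{lemma}\label{l:codeg}
With probability at least $1-n^{-K-1}$, for all distinct vertices $a,y$,
\[
(A^2)_{ay}=d^2/n+O(d\sqrt\eta),\qquad (A\xvec)_y=O(d^2\eta).
\]
\end{lemma}

\begin{proof}
Fix $y\ne z$. Let $U$ be the set of other vertices adjacent to exactly one of $y$ and $z$. Condition on $U$ and on all pairs except those joining $\{y,z\}$ to $U$. The neighbours of $y$ and of $z$ then form a uniform partition of $U$ into two parts of fixed sizes. These sizes differ by at most $r$, and $|U|\le3d$.

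Let $\varphi\in[-1,1]^n$ be determined by the conditioning. The conditional mean of $(A\varphi)_y-(A\varphi)_z$ has absolute value at most $r+2$. By Hoeffding's inequality for sampling without replacement~\cite{Hoeffding}, with probability at least $1-n^{-K-5}$,
\[
(A\varphi)_y-(A\varphi)_z=O\bigl(r+\sqrt{d\log n}\bigr)=O(d\sqrt\eta).
\]
We use this for all $y,z$ and for the following vectors $\varphi$.

First, for each third vertex $a$, let $\varphi$ indicate the neighbours of $a$ other than $y$ and $z$. This gives $(A^2)_{ay}-(A^2)_{az}=O(d\sqrt\eta)$. The average of $(A^2)_{az}$ over $z\ne a$ is $\sum_{b:\,ab\in G}(d_b-1)/(n-1)=d^2/n+O(r+1)$, so the first estimate follows. The second is trivial if $r=0$. Otherwise take $\varphi=\xvec/r$, which gives $(A\xvec)_y-(A\xvec)_z=O(d^2\eta)$. The average of $(A\xvec)_z$ over all $z$ is $\|\xvec\|_2^2/n\le r^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:count}]
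Assume the conclusions of Lemma~\ref{l:codeg}. We have $A\one=\dvec$ and $A\dvec=d\dvec+A\xvec$. Since $A$ is nonnegative, it follows entry by entry that
\begin{equation}\label{e:powers}
A^i\one=(1+O(\eta))\,d^{\,i-1}\dvec\qquad(1\le i\le4).
\end{equation}
Write column $u$ of $A^2$ as $\alpha_u\one+\zvec_u$ with $\zvec_u\perp\one$, and do the same for $v$. Then $\alpha_u=(1+O(\eta))dd_u/n$ by \eqref{e:powers}, and $\|\zvec_u\|_2^2=O(d^2+nd^2\eta)=O(nd^2\eta)$ by Lemma~\ref{l:codeg}. Also $\|\xvec\|_2^2\le nd^2\eta$ and $\|A\|_2\le2d$. Hence
\begin{equation}\label{e:A5}
(A^5)_{uv}=\alpha_u\alpha_vnd+\alpha_u\xvec^{\mathrm T}\zvec_v+\alpha_v\xvec^{\mathrm T}\zvec_u+\zvec_u^{\mathrm T}A\zvec_v=\frac{d^3d_ud_v}n+O(nd^3\eta).
\end{equation}
Let $B=\one\one^{\mathrm T}-A$. Expanding the products and using \eqref{e:powers} and \eqref{e:A5}, we find
\begin{align*}
(ABABA)_{uv}&=d_ud_v\bigl(nd-2d^2+d^3/n\bigr)+O(\eta T^+)=M^++O(\eta T^+),\\
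(BABAB)_{uv}&=\bigl(n^2-n(d_u+d_v)+d_ud_v\bigr)\bigl(d^2-d^3/n\bigr)+O(\eta T^-)=M^-+O(\eta T^-).
\end{align*}
These entries count the tuples with the adjacency pattern of a $+$switching or a $-$switching, with repeated vertices allowed. The tuples for which $u,a_1,\ldots,a_4,v$ are distinct are exactly the switchings of $G\setminus\{e\}$. For either sign, there are $O(nd^2)=O(\eta T^\sigma)$ tuples with old pairs in $G$ and a repeated vertex. As $M^\sigma=\Theta(T^\sigma)$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BKY} R. Bauerschmidt, A. Knowles and H.-T. Yau, Local semicircle law for random regular graphs, \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{Beame} P. Beame, A switching lemma primer, technical report, University of Washington, 1994.

\bibitem{BIM} N. Behague, D. Il'kovi\v c and R. Montgomery, A proof of the Kim--Vu sandwich conjecture, arXiv:2510.20765.

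\bibitem{BK} S. Ben-Shimon and M. Krivelevich, Random regular graphs of non-constant degree: concentration of the chromatic number, \emph{Discrete Math.} 309 (2009).

\bibitem{CS} K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II, \emph{Discrete Comput. Geom.} 4 (1989).

\bibitem{Cook} N. A. Cook, Discrepancy properties for random regular digraphs, \emph{Random Structures Algorithms} 50 (2017).

\bibitem{CFRR} C. Cooper, A. Frieze, B. Reed and O. Riordan, Random regular graphs of non-constant degree: independence and chromatic number, \emph{Combin. Probab. Comput.} 11 (2002).

\bibitem{DFRS} A. Dudek, A. Frieze, A. Ruci\'nski and M. \v Sileikis, Embedding the Erd\H os--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity, \emph{J. Combin. Theory Ser. B} 122 (2017).

\bibitem{GIM} P. Gao, M. Isaev and B. D. McKay, Sandwiching random regular graphs between binomial random graphs, \emph{Proc. SODA 2020}; arXiv:1906.02886.

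\bibitem{GIM2} P. Gao, M. Isaev and B. D. McKay, Kim--Vu's sandwich conjecture is true for $d\gg\log^4n$, arXiv:2011.09449.

\bibitem{Hastad} J. H\aa stad, Almost optimal lower bounds for small depth circuits, \emph{Proc. STOC 1986}.

\bibitem{Heckel} A. Heckel, Non-concentration of the chromatic number of a random graph, \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem{HR} A. Heckel and O. Riordan, How does the chromatic number of a random graph vary?, \emph{J. London Math. Soc.} 108 (2023); arXiv:2103.14014.

\bibitem{Hoeffding} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).

\bibitem{KV} J. H. Kim and V. H. Vu, Sandwiching random graphs: universality between random graph models, \emph{Adv. Math.} 188 (2004).

\bibitem{KRRS} T. Klimo\v sov\'a, C. Reiher, A. Ruci\'nski and M. \v Sileikis, Sandwiching biregular random graphs, \emph{Combin. Probab. Comput.} 32 (2023).

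\bibitem{KSVW} M. Krivelevich, B. Sudakov, V. H. Vu and N. C. Wormald, Random regular graphs of high degree, \emph{Random Structures Algorithms} 18 (2001).

\bibitem{McD} C. McDiarmid, Clutter percolation and random graphs, \emph{Math. Programming Stud.} 13 (1980).

\bibitem{McKay} B. D. McKay, Subgraphs of random graphs with specified degrees, \emph{Congr. Numer.} 33 (1981).

\bibitem{MW} B. D. McKay and N. C. Wormald, Uniform generation of random regular graphs of moderate degree, \emph{J. Algorithms} 11 (1990).

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Scott} A. Scott, On the concentration of the chromatic number of random graphs, arXiv:0806.0178.

\end{thebibliography}

\end{document}
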